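\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{eucal}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\ovt}{\,\bar\otimes\,}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Product rigidity with an arbitrary tensor factor]{Product rigidity in von Neumann and C$^*$-algebras with an arbitrary tensor factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce a class $\mathscr C$ of II$_1$ factors that contains Drimbe's s-malleable factors, all non-amenable biexact factors, and the factors of weakly malnormal amalgams and of groups hyperbolic relative to exact subgroups. If $L(\Lambda)$ is a finite tensor product of factors from $\mathscr C$, then $\Lambda$ is the corresponding direct product. This remains true in the presence of one further, arbitrary, II$_1$ tensor factor, provided that $\Lambda$ has no infinite amenable commensurated subgroup. Such a proviso is necessary: we construct a directly indecomposable group $\Lambda$ with $L(\Lambda)\cong L(\mathbb F_\infty)\ovt R$. Along the way we prove that all biexact groups are relatively solid, as conjectured by Ding and Drimbe.
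\end{abstract}

\maketitle

\section{Introduction}

The von Neumann algebra $L(\Gamma)$ of a countable group is a II$_1$ factor exactly when $\Gamma$ is icc and non-trivial. By Connes' theorem, all amenable icc groups give the hyperfinite factor $R$. For non-amenable groups, Popa's deformation/rigidity theory has shown that $L(\Gamma)$ can retain much of the structure of $\Gamma$, and sometimes all of it \cite{IPV10}. This paper is about direct products: when does a tensor decomposition of $L(\Lambda)$ come from a direct product decomposition of $\Lambda$?

Chifan, de Santiago and Sinclair \cite{CdSS15} proved that it does when the tensor factors arise from hyperbolic groups. This {\it product rigidity} was extended to biexact groups in \cite{CD-AD20}. Drimbe \cite{Dr20} established it for two classes $\mathscr M$ and $\mathscr M_{wr}$ of factors with s-malleable deformations. These cover his class $\mathcal A$, which includes the icc groups with positive first $\ell^2$-Betti number, amalgams over amenable almost malnormal subgroups, and wreath products with amenable base and non-amenable acting group. More recently, Curda and Drimbe \cite{CD26} treated relatively solid groups and a class $\mathcal C_{AFP}$ of amalgams over amenable subgroups. Ariza Mej\'ia, Chifan and Fern\'andez Quero \cite[Theorem 5.2]{AMCFQ26} gave a splitting criterion involving a solid tensor factor, and Chifan and Vijayakumar Nair \cite{CVN26} treated twisted factors of biexact groups. Infinite direct sums of property (T) groups are studied in \cite{CU18,DD25,AMCOS25}.

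The product rigidity theorems in these papers concern products in which every factor is of a prescribed kind. Our aim is to allow one tensor factor to be arbitrary, and at the same time to enlarge the list of admissible remaining factors.

Call a tracial von Neumann algebra $P$ {\it relatively solid} if, for every tracial $N$ and all commuting subalgebras $A,B\subset N\ovt P$, either $A\prec N$ or $B$ is amenable relative to $N$.

{\bf Class $\mathscr C$.} A II$_1$ factor belongs to $\mathscr C$ if it is an amplification of one of the following.
\begin{enumerate}
\item A factor from the class $\mathscr M$ or $\mathscr M_{wr}$ of \cite{Dr20}, for instance $L(\Gamma)$ with $\Gamma\in\mathcal A$. In $\mathscr M_{wr}$ the base is understood to be non-trivial and the orbits infinite.
\item A non-amenable relatively solid factor. By Theorem \ref{D} below, this includes every non-amenable biexact factor in the sense of \cite{DP23}.
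\item $L(\Gamma)$, where $\Gamma$ is icc, finitely generated, non-elementary, and hyperbolic relative to finitely many proper exact subgroups.
\item $L(\Gamma_1*_\Sigma\Gamma_2)$, where $[\Gamma_1:\Sigma]\ge2$, $[\Gamma_2:\Sigma]\ge3$, and finitely many conjugates of $\Sigma$ have trivial intersection.
\end{enumerate}
In (4) the groups $\Gamma_1,\Gamma_2,\Sigma$ are otherwise arbitrary. This family contains the subclass $\mathcal C^0_{AFP}$ of \cite{CD26}, and the right-angled Artin groups whose graph has at least two vertices and is not a join (see \cite{MO15}).

\begin{main}\label{A}
Let $M_1,\dots,M_n\in\mathscr C$ with $n\geq1$, and let $M_0$ be either $\mathbb C$ or an arbitrary II$_1$ factor. Let $\Lambda$ be a countable group with $L(\Lambda)=(M_0\ovt M_1\ovt\cdots\ovt M_n)^t$ for some $t>0$. Assume one of the following.
\begin{enumerate}[(a)]
\item $M_0=\mathbb C$.
\item $M_1,\dots,M_n$ have property (T), and no corner of any of them embeds into a corner of $M_0\ovt M_0$.
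\item $\Lambda$ has no infinite amenable commensurated subgroup.
\item $\Lambda$ has trivial amenable radical, and either $M_1,\dots,M_n$ have property (T) or $\Lambda$ is not inner amenable.
\end{enumerate}
Then there are a decomposition $\Lambda=\Lambda_0\times\dots\times\Lambda_n$, a unitary $u\in L(\Lambda)$ and $t_0,\dots,t_n>0$ with $t_0\cdots t_n=t$ such that $uL(\Lambda_i)u^*=M_i^{t_i}$ for all $i$. (If $M_0=\mathbb C$, then $\Lambda_0$ is trivial and $t_0=1$.)
\end{main}

Case (a) contains \cite[Theorems A and 5.2]{Dr20} and the product rigidity theorems of \cite{CdSS15,CD-AD20}. It also contains those of \cite{CD26} for relatively solid groups and for $\mathcal C_{AFP}^0$, though not for all of $\mathcal C_{AFP}$. The families may be mixed freely, and (3) and (4) appear to be new in this generality. Exactly as in \cite[Corollary B]{Dr20}, it follows that a finite product of W$^*$-superrigid groups with factors in $\mathscr C$ is W$^*$-superrigid.

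Like (a), case (b) assumes nothing about $\Lambda$. Its non-embedding condition holds for every $M_0$ with the Haagerup property \cite{CJ85}, such as $R$ or an infinite tensor product of free group factors. Cases (c) and (d) impose no structure on $M_0$, which need not be prime, full, exact or a group factor. Condition (c) is automatic when the tensor product has no diffuse amenable quasi-regular subalgebra. The condition on the radical in (d) is detected by the reduced C$^*$-algebra, which gives the following.

\begin{mcor}\label{B}
Let $\Gamma_0,\dots,\Gamma_n$ be countable groups with trivial amenable radical such that $L(\Gamma_i)\in\mathscr C$ for $i\ge1$, and put $\Gamma=\Gamma_0\times\dots\times\Gamma_n$. Assume that $\Gamma_1,\dots,\Gamma_n$ have property (T), or that $\Gamma$ is properly proximal.

If $C^*_r(\Lambda)\cong C_r^*(\Gamma)$, then $\Lambda=\Lambda_0\times\dots\times\Lambda_n$ with $L(\Lambda_i)$ stably isomorphic to $L(\Gamma_i)$ for all $i$.
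\end{mcor}

For example, one may take $\Gamma_1$ icc hyperbolic with property (T) and $\Gamma_0$ any group with trivial amenable radical.

One cannot simply omit the alternatives (a)--(d) from Theorem \ref{A}.

\begin{main}\label{C}
There is a countable icc group $\Lambda$ with $L(\Lambda)\cong R\ovt L(\mathbb F_\infty)$ such that $\Lambda$ has trivial amenable radical and no two non-trivial normal subgroups of $\Lambda$ commute.
\end{main}

Thus property (T) cannot be deleted from (b) or (d), and ``commensurated'' cannot be replaced by ``normal'' in (c). The construction is modelled on Vaes' inner amenable group without property Gamma \cite{Va09}. A different failure of product rigidity, for twisted factors, appears in \cite[Theorem F]{CVN26}. We do not know whether the assumption on the radical in (d) is needed, nor whether Theorem \ref{A} holds for every full $M_0$.

Our last result is needed for families (2) and (3). Its second assertion was conjectured by Ding and Drimbe \cite{DD25}. It was known for abelian $N$, for weakly amenable $\Gamma$, and for $N$ with the W$^*$CMAP; see the references in \cite{DD25}.

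\begin{main}\label{D}
Every biexact tracial von Neumann algebra is relatively solid. If $\Gamma$ is a biexact group, $\Gamma\curvearrowright N$ is any trace preserving action, and $A,B\subset p(N\rtimes\Gamma)p$ commute, then $A\prec N$ or $B$ is amenable relative to $N$.
\end{main}

{\bf Outline of the proof of Theorem \ref{A}.} Suppose that $M=L(\Lambda)=P\ovt Q$ with $P\in\mathscr C$, and let $\Delta(u_g)=u_g\otimes u_g$ be the comultiplication. The structure of $P$ shows that either $\Delta(Q)\prec M\ovt Q$ or $\Delta(P)$ is amenable relative to $M\ovt Q$, and likewise with $\Delta(P)$ and $\Delta(Q)$ interchanged. The proof in \cite{Dr20} continues by using similar information about the factors of $Q$, which we do not have. Three arguments replace it.

First, a symmetry of $\ell^2(\Lambda\times\Lambda)$ shows that $\Delta(P)$ and $\Delta(Q)$ cannot both be amenable relative to $M\ovt Q$. Second, $\Delta(P)\prec M\ovt Q$ would produce a non-trivial $\Lambda$-invariant abelian subalgebra of $M$, and hence a non-trivial amenable radical. We are left with
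\[
\Delta(Q)\prec M\ovt Q .
\]
Ioana's ultrapower technique \cite{Io11}, in the form given in \cite{Dr20}, then yields a subgroup $\Sigma$ that corresponds to $Q$. Third, we prove that $\Sigma$ is commensurated, and that the only obstruction to splitting $\Lambda$ is an infinite FC-center of $\Sigma$. This obstruction is realized in Theorem \ref{C}.

{\bf Organization of the paper.} Section 2 collects the tools. In Section 3 we prove Theorem \ref{D} and the dichotomy for class $\mathscr C$. Section 4 contains the three arguments above. The remaining main results are proved in Section 5.

\section{Preliminaries}

\subsection{Terminology}
Groups are countable and tracial von Neumann algebras are separable. We write $(M)_1$ for the unit ball of $M$, $J$ for the canonical conjugation of $L^2(M)$, and $\langle M,e_B\rangle=(JBJ)'$ for the basic construction, with trace $\mathrm{Tr}$. A subalgebra $A$ of a II$_1$ factor $M$ is a {\it tensor factor} if $M=A\ovt(A'\cap M)$. A II$_1$ factor is {\it full} if it does not have property Gamma. For $x\in L(\Lambda)$ we put $x(g)=\tau(xu_g^*)$.

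A subgroup is {\it commensurated} if it is commensurable with each of its conjugates. The {\it FC-center} of a group is the union of its finite conjugacy classes; it is an amenable subgroup.

A subalgebra $A\subset pMp$ is {\it amenable relative to} $B$ if $p\langle M,e_B\rangle p$ carries an $A$-central positive functional that restricts to $\tau$ on $pMp$ \cite{OP07}. For $p=1$, it is equivalent that the $M$-$A$-bimodule $L^2(M)$ be weakly contained in $L^2(M)\otimes_BL^2(M)$. Relative amenability passes to the intersection of two regular subalgebras that form a commuting square \cite[Proposition 2.7]{PV11}.

\subsection{Intertwining-by-bimodules}
For unital subalgebras $A,B\subset M$, let $\cF(A,B)\subset L^2(M)$ be the closed span of the $A$-$B$-subbimodules of finite right $B$-dimension, and let $R(A,B)$ be the projection onto it. Popa's relation $A\prec B$ means that $\cF(A,B)\neq0$. Equivalently, no sequence $a_k$ in a given group of unitaries generating $A$ satisfies $\|E_B(xa_ky)\|_2\to0$ for all $x,y\in M$ \cite{Po03}. We write $A\prec^sB$ if $Ar\prec B$ for all non-zero projections $r\in A'\cap M$.

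We use the standard properties in \cite[Lemmas 2.4--2.8]{DHI16} and \cite[Lemmas 3.5 and 3.7]{Va08} without further comment. In particular, $A\prec B$ implies $B'\cap M\prec A'\cap M$, and $A\prec B\prec^sC$ implies $A\prec C$. Note that $\cF(A,B)$ is invariant under left multiplication by the normalizer of $A$ and right multiplication by the normalizer of $B$.

The next lemma is a convenient form of Popa's convexity argument.

\begin{lemma}\label{conc}
Let $p_k\in\langle M,e_B\rangle$ be projections of finite trace that increase to $1$.
\begin{enumerate}
\item A vector $\xi$ lies in $\cF(A,B)$ if and only if $\sup_{a\in(A)_1}\|(1-p_k)a\xi\|_2\to0$.
\item There are $a_k\in\cU(A)$ with $a_k^*p_ka_k\to R(A,B)$ strongly. The same $a_k$ can be used for two given pairs $(B,(p_k))$ and $(B',(p_k'))$.
\end{enumerate}
\end{lemma}

{\it Proof.} Let $f\in A'\cap\langle M,e_B\rangle$ be a projection of finite trace. For $x\in M$ and $a\in(A)_1$,
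\[
\|(1-p_k)af\hat x\|_2=\|(1-p_k)faxe_B\|_{2,\mathrm{Tr}}\le\|(1-p_k)f\|_{2,\mathrm{Tr}}\|x\|\to0 .
\]
The vectors $f\hat x$ are total in $\cF(A,B)$, so the condition in (1) is necessary.

Put $r=1-R(A,B)$ and $T=rp_kr$. The element of minimal $\|\cdot\|_{2,\mathrm{Tr}}$ in the closed convex hull of $\{a^*Ta\mid a\in\cU(A)\}$ commutes with $A$, has finite trace and is supported under $r$. Hence it is zero. The same holds for $T\oplus T'$ in $\langle M,e_B\rangle\oplus\langle M,e_{B'}\rangle$. We can therefore choose $a_k$ so that $\|p_ka_k\eta\|_2$ and $\|p_k'a_k\eta'\|_2$ are at most $1/k$ for the first $k$ terms $\eta,\eta'$ of dense sequences in $\cF(A,B)^\perp$ and $\cF(A,B')^\perp$. This proves (2), which in turn gives sufficiency in (1). \hfill$\blacksquare$

We use the lemma in two situations. In the first, $M=N\ovt L(G)$ and $B=N\ovt L(H)$ for a subgroup $H<G$. Let $\Pi_S$ be the projection onto $L^2(N)\otimes\ell^2(S)$, and take $p_k=\Pi_{F_kH}$, where the finite sets $F_k$ increase to $G$. A set $X\subset L^2(M)$ is {\it concentrated on left cosets of $H$} if $\sup_{\xi\in X}\|(1-\Pi_{F_kH})\xi\|_2\to0$.

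\begin{lemma}\label{commute}
Let $A\subset N\ovt L(G)$, and put $R_H=R(A,N\ovt L(H))$ for $H<G$. Then $R_HR_K=R_{H\cap K}$ for all subgroups $H,K<G$.
\end{lemma}

{\it Proof.} The projections $\Pi_{F_kH}$ and $\Pi_{F_kK}$ commute, so $R_H$ and $R_K$ commute by Lemma \ref{conc}(2). Since $F_kH\cap F_kK$ is a finite union of left cosets of $H\cap K$, Lemma \ref{conc}(1) identifies the range of $R_HR_K$ with that of $R_{H\cap K}$. \hfill$\blacksquare$

In the second situation, $M=P\ovt Q$ and $B=Q$. Fix an orthonormal basis $(x_i)$ of $L^2(P)$ consisting of elements of $P$, and put
\begin{equation}\label{pk}
p_k(x)=\sum_{i\le k}x_iE_Q(x_i^*x).
\end{equation}
An operator norm bounded set $X\subset M$ is {\it $Q$-tight} if $\sup_{x\in X}\|(1-p_k)x\|_2\to0$. Approximation by elements of the algebraic tensor product $P\odot Q$ shows that $yXy'$ is then $Q$-tight for all $y,y'\in M$. By \eqref{pk}, the product of two $Q$-tight sets is $Q$-tight as well.

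\subsection{The comultiplication}
Let $M=L(\Lambda)$ with $\Lambda$ icc, and define $\Delta:M\to M\ovt M$ by $\Delta(u_g)=u_g\otimes u_g$. The following facts are well known; compare \cite[Proposition 7.2]{IPV10}.

\begin{lemma}\label{comult}
We have $\Delta(M)'\cap(M\ovt M)=\mathbb C1$. Moreover, for subalgebras $A,B\subset M$:
\begin{enumerate}
\item If $T\in M\ovt\langle M,e_B\rangle$ commutes with $\Delta(M)$, then $(\tau\otimes\id)(T)$ commutes with $M$. In particular, $\Delta(M)\prec M\ovt B$ implies $M\prec B$.
\item If $\Delta(M)$ is amenable relative to $M\ovt B$, then $M$ is amenable relative to $B$. If $\Delta(A)$ is amenable relative to $M\otimes1$, then $A$ is amenable.
\item If $A$ and $Q$ are tensor factors of $M$ and $\Delta(A)\prec M\ovt Q$, then $\Delta((A)_1)$ is $(M\ovt Q)$-tight. That is,
\begin{equation}\label{tight}
\lim_k\sup_{a\in(A)_1}\sum_{g\in\Lambda}|a(g)|^2\,\|(1-p_k)u_g\|_2^2=0 .
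\end{equation}
\end{enumerate}
\end{lemma}

{\it Proof.} The first assertion follows from the icc property. In (1), the slice commutes with every $u_g$. In (2), restrict a $\Delta(M)$-central state to $1\otimes\langle M,e_B\rangle$. The restriction is invariant under every $\mathrm{Ad}(u_g)$ and extends $\tau$, so it is $M$-central. The second part of (2) is \cite[Proposition 7.2(4)]{IPV10}. In (3), the projection $R(\Delta(A),M\ovt Q)$ commutes with the left action of $\Delta(M)$ and the right action of $M\ovt M$. Hence it equals $1$, and Lemma \ref{conc} applies. \hfill$\blacksquare$

If $A\subset M$ is a tensor factor and $\Sigma<\Lambda$, then $\cF(A,L(\Sigma))$ is a left $M$-module. Therefore
\[
\cF(A,L(\Sigma))=L^2(M)\,z(A,\Sigma)
\]
for a projection $z(A,\Sigma)\in L(\Sigma)'\cap M$, and $z(A,g\Sigma g^{-1})=u_gz(A,\Sigma)u_g^*$.

We quote two results. The first rests on \cite{Io11} and \cite{IM19}. The second is a form of \cite[Theorem 6.1]{DHI16}.

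\begin{theorem}[{\cite[Theorem 4.2]{Dr20}}]\label{ultra}
Let $M=L(\Lambda)=P\ovt Q$ with $P$ a full II$_1$ factor. If $B\subset M$ satisfies $\Delta(B)\prec M\ovt Q$, then there is $\Sigma<\Lambda$ with $B\prec L(\Sigma)$ and $L(\Sigma)\prec Q$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.3]{Dr20}}]\label{split}
Let $M=L(\Lambda)=P\ovt Q$ for II$_1$ factors $P,Q$. Suppose that subgroups $\Sigma,\Theta<\Lambda$ satisfy
\[
L(\Sigma)\prec^sQ,\quad Q\prec L(\Sigma),\quad L(\Theta)\prec P,\quad P\prec L(\Theta).
\]
Then there are a decomposition $\Lambda=\Lambda_P\times\Lambda_Q$, a unitary $u\in M$ and $s>0$ with $uL(\Lambda_P)u^*=P^s$ and $uL(\Lambda_Q)u^*=Q^{1/s}$.
\end{theorem}

When this conclusion holds, we say that $\Lambda$ {\it splits along} $P\ovt Q$.

\section{Commuting subalgebras and class $\mathscr C$}

\subsection{Relative solidity of biexact algebras}
We recall the definitions from \cite{DKEP23,DP23}. Let $\mathcal J$ be a finite non-empty family of subalgebras of a tracial von Neumann algebra $P$. Let $\mathbb X\subset\mathbb B(L^2(P))$ be the hereditary C$^*$-subalgebra generated by the operators $xJyJe_{P_0}$, with $x,y\in P$ and $P_0\in\mathcal J$. Let $\mathbb K$ be the closure of $\mathbb X$ for the norm $\|T\|_{\infty,1}=\sup_{x,y\in(P)_1}|\langle T\hat x,\hat y\rangle|$, and put
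\[
\mathbb S=\{T\in\mathbb B(L^2(P))\mid[T,JxJ]\in\mathbb K\text{ for all }x\in P\}.
\]
Then $P$ is {\it biexact relative to $\mathcal J$} if there are completely positive contractions $\phi_j:P\to\mathbb M_{n_j}$ and $\psi_j:\mathbb M_{n_j}\to\mathbb S$ with $\psi_j\phi_j(x)\to x$ in the $P$-topology for all $x\in P$. This topology is defined by the seminorms
\[
s^\rho_\omega(T)=\inf\{\rho(a^*a)^{1/2}\,\|Z\|\,\omega(b^*b)^{1/2}\mid T=a^*Zb,\ a,b\in P\},
\]
where $\rho,\omega$ are normal positive functionals on $P$. Biexactness is the case $\mathcal J=\{\mathbb C1\}$. A group is biexact relative to subgroups $H_i$ if and only if its von Neumann algebra is biexact relative to the $L(H_i)$ \cite[Theorem 6.2]{DP23}.

\begin{theorem}\label{solid}
Let $P$ be biexact relative to $\mathcal J$, let $N$ be any tracial von Neumann algebra, and put $\cM=N\ovt P$. Let $A,B\subset p\cM p$ be commuting subalgebras. If $A\nprec N\ovt P_0$ for all $P_0\in\mathcal J$, then $B$ is amenable relative to $N$.
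\end{theorem}

The use of Arveson's theorem in this context is due to Ozawa \cite{Oz03}, and the passage to a normal bimodule is in the spirit of \cite{DKEP23}. The point of the proof is to obtain a state on the basic construction acting on the {\it right}, by averaging over $P$ acting on the {\it left}. No approximation inside $N\ovt P$ is then needed.

{\it Proof.} Choose $a_i\in\cU(A)$ with $\|E_{N\ovt P_0}(xa_iy)\|_2\to0$ for all $x,y\in\cM$ and $P_0\in\mathcal J$. Let $\xi=(a_i)_i$, viewed in a Hilbert space ultrapower of $L^2(\cM)$, and let $\mathcal K$ be the closed span of $\cM\xi\cM$. The left and right actions of $\cM$ on $\mathcal K$ are normal, and $b\xi=\xi b$ for $b\in B$. Compressing the diagonal action to $\mathcal K$ gives a u.c.p.\ map
\[
\Theta:\mathbb B(L^2(\cM))\to\mathbb B(\mathcal K),
\]
which is bimodular for both actions of $\cM$. Let $\mathcal D\subset\mathbb B(\mathcal K)$ be the von Neumann algebra generated by the left action of $N$ and the right action of $\cM$.

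{\bf Claim.} $\Theta(1\otimes\mathbb S)\subset\mathcal D'$.

By the choice of the $a_i$ we have $\Theta(1\otimes e_{P_0})=0$ for $P_0\in\mathcal J$. Hence $\Theta(1\otimes\mathbb X)=0$. Expand $x\in(\cM)_1$ along an orthonormal basis of $L^2(N)$ contained in $N$. Its coefficients $x_l\in P$ satisfy $\sum_lx_l^*x_l\le1$ and $\sum_lx_lx_l^*\le1$. So the noncommutative Grothendieck inequality \cite{Ha85} gives
\[
|\langle(1\otimes T)\hat x,\hat y\rangle|\le2\|T\|_{\infty,1}\qquad\text{for }x,y\in(\cM)_1 .
\]
The vectors in $\cM\xi\cM$ are represented by bounded sequences in $\cM$, so $\Theta(1\otimes\mathbb K)=0$. Thus, for $T\in\mathbb S$, the operator $\Theta(1\otimes T)$ commutes with the right action of $P$. It also commutes with both actions of $N$. By normality it commutes with $\mathcal D$, which proves the claim.

Let $\lambda$ be the left action of $P$ on $\mathcal K$. By bimodularity and normality, each matrix coefficient of $T\mapsto\Theta(1\otimes T)$ is dominated by some $s_\omega^\rho$. Hence $\lambda:P\to\mathcal D'$ is a pointwise weak limit of the maps $\Theta(1\otimes\psi_j\phi_j(\cdot))$, which factor through matrix algebras. It follows that $x\otimes d\mapsto\lambda(x)d$ is continuous on $P\otimes_{\min}\mathcal D$. Extend it to a u.c.p.\ map $\Psi$ on $P\otimes_{\min}\mathbb B(\mathcal K)$ by Arveson's theorem, and put $\Phi(T)=\Psi(1\otimes T)$. By the multiplicative domain principle, $\Phi$ is $\mathcal D$-bimodular and takes values in $\lambda(P)'$.

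Now let $T\in N'=J\langle\cM,e_N\rangle J$. Both $\Theta$ and $\Phi$ are bimodular for the left action of $N$, so $\Phi\Theta(T)$ commutes with that action. It commutes with $\lambda(P)$ too, and hence with the left action of $\cM$. Define $\varphi(T)=\langle\Phi\Theta(T)\xi,\xi\rangle$. Since $\Phi\Theta$ is bimodular for the right action of $\cM$, the functional $\varphi$ is the trace on $Jp\cM pJ$, and for $b\in\cU(B)$,
\[
\varphi(JbJ\,T\,Jb^*J)=\langle\Phi\Theta(T)\xi b,\xi b\rangle=\langle\Phi\Theta(T)b\xi,b\xi\rangle=\varphi(T).
\]
Thus $B$ is amenable relative to $N$. \hfill$\blacksquare$

{\it Proof of Theorem \ref{D}.} The first assertion is Theorem \ref{solid} with $\mathcal J=\{\mathbb C1\}$. For the second, let $\cM=N\rtimes\Gamma$ and let $\delta:\cM\to\cM\ovt L(\Gamma)$ be the dual coaction. Theorem \ref{solid} shows that $\delta(A)\prec\cM\otimes1$ or that $\delta(B)$ is amenable relative to $\cM\otimes1$. By the reduction to trivial actions in the proof of \cite[Lemma 4.1]{PV11}, these imply respectively that $A\prec N$ or that $B$ is amenable relative to $N$. \hfill$\blacksquare$

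\subsection{A dichotomy for class $\mathscr C$}
Every factor in $\mathscr C$ is full. For family (1), see \cite[Section 3]{Dr20}. The factors in (2) are solid and non-amenable, so \cite[Proposition 7]{Oz03} applies. The groups in (3) are not inner amenable \cite{DGO17}. For (4), see \cite[Corollary 6.2]{Io12}. Beyond fullness, the following is the only property of $\mathscr C$ that we will use.

\begin{theorem}\label{dich}
Let $M=L(\Lambda)=P\ovt Q=A\ovt B$ be two decompositions into II$_1$ factors, with $P\in\mathscr C$. Then $\Delta(A)\prec M\ovt Q$ or $\Delta(B)$ is amenable relative to $M\ovt Q$.
\end{theorem}

{\it Proof.} Neither alternative is affected if we pass from $P\ovt Q$ to $P^s\ovt Q^{1/s}$. So we may assume that $P$ itself is one of the listed factors. Put $N=M\ovt Q$, so that $M\ovt M=N\ovt P$. Suppose that both alternatives fail. Since $\Delta(M)$ has trivial relative commutant, no corner $\Delta(B)r$ with $0\ne r\in\Delta(B)'\cap(M\ovt M)$ is amenable relative to $N$. By Lemma \ref{comult}, for every $P_0\subset P$,
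\begin{equation}\label{large}
\Delta(M)\prec N\ovt P_0\quad\Longrightarrow\quad P\prec_PP_0 .
\end{equation}

{\bf Family (1).} We follow the two cases in the proof of \cite[Theorem 5.1]{Dr20}, which use nothing about $Q$.

Let $P\in\mathscr M$, with deformation $(\alpha_t)$. The axioms of $\mathscr M$ and \cite[Theorem 3.2(1)]{Dr20} show that $\id\otimes\alpha_t\to\id$ uniformly on the unit ball of $\Delta(A)$, and then on that of $\Delta(M)$. Extend $\alpha_t$ by the identity on $Q$. Given $\varepsilon>0$, for small $t$ we have $\|\alpha_t(u_g)-u_g\|_2\le\varepsilon$ for all $g\in\Lambda$. The element $\eta$ of minimal norm in the closed convex hull of $\{\alpha_t(u_g)u_g^*\}$ satisfies $\|\eta-1\|_2\le\varepsilon$ and $\alpha_t(x)\eta=\eta x$ for all $x\in M$. Hence $\alpha_t\to\id$ uniformly on $(P)_1$, contrary to the definition of $\mathscr M$.

Let $P=B_0^I\rtimes G\in\mathscr M_{wr}$. Then \cite[Theorem 3.1]{BV12} and \cite[Theorem 4.2]{IPV10} give $\Delta(M)\prec N\ovt P_0$, where $P_0=L(G)$ or $P_0=B_0^I\rtimes\mathrm{Stab}(i)$ for some $i\in I$. This contradicts \eqref{large}.

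{\bf Family (2).} Here the definition gives a contradiction at once.

{\bf Family (3).} The group $\Gamma$ is biexact relative to its peripheral subgroups, by the theorem of Chifan, Toyosawa and Yang \cite{CTY26}. So Theorem \ref{solid} gives $\Delta(A)\prec N\ovt L(H)$ for a peripheral subgroup $H$. This subgroup is almost malnormal \cite[Proposition 4.33]{DGO17} and has infinite index. Since $\Delta(A)\nprec N$, the usual control of relative commutants \cite[Remark 3.8 and Lemma 4.2]{Va08} yields $\Delta(M)\prec N\ovt L(H)$. This contradicts \eqref{large}.

{\bf Family (4).} Write $P=L(\Gamma)$ with $\Gamma=\Gamma_1*_\Sigma\Gamma_2$. By \cite[Theorem A]{Va13}, in the form \cite[Theorem 2.10]{CD26}, one of the following holds:
\begin{itemize}
\item $\Delta(M)\prec N\ovt L(\Gamma_i)$ for some $i$;
\item $\Delta(M)$ is amenable relative to $N\ovt L(\Sigma)$;
\item $\Delta(C)\prec N\ovt L(\Sigma)$ for $C=A$ or $C=B$.
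\end{itemize}
The first contradicts \eqref{large}. The second contradicts Lemma \ref{comult}(2), since $\Sigma$ is not co-amenable in $\Gamma$. We show that the third implies $\Delta(C)\prec N$. This finishes the proof, because then $\Delta(C)\prec^sN$ and $\Delta(C)$ is amenable relative to $N$.

Let $E=\Gamma/\Sigma$ be the edge set of the Bass--Serre tree. For $e\in E$ with stabilizer $\Sigma_e$, put $R_e=R(\Delta(C),N\ovt L(\Sigma_e))\neq0$. By Lemma \ref{commute}, these projections generate an abelian von Neumann algebra
\[
\mathcal Z\subset\Delta(M)'\cap(M\ovt\langle M,e_Q\rangle).
\]
Conjugation by the right action of $\Gamma$ permutes the $R_e$ according to $\Gamma\curvearrowright E$.

Consider the state $\omega(T)=\langle T\hat1,\hat1\rangle$ on $\mathcal Z$. It is faithful, because $\Delta(M)(M\otimes1)$ is total in $L^2(M\ovt M)$. It is also $\Gamma$-invariant. Indeed, by Lemma \ref{comult}(1), $(\tau\otimes\id)(T)$ is right multiplication by an element of $P$, so $\langle T(1\otimes v),1\otimes v\rangle=\omega(T)$ for every $v\in\cU(P)$.

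The joint distribution of the $R_e$ is thus a $\Gamma$-invariant random subset $Y\subset E$, which is non-empty with positive probability. If $e''$ lies between $e$ and $e'$, then $\Sigma_e\cap\Sigma_{e'}\subset\Sigma_{e''}$, so $R_eR_{e'}\le R_{e''}$. Hence $Y$ is almost surely convex.

Suppose that $\emptyset\neq Y\neq E$ with positive probability. Then the event $\{\emptyset\ne Y\subset\mathfrak h\}$ has positive probability for some half-tree $\mathfrak h$. Every edge lies on the axis of a hyperbolic element, so there is $\gamma\in\Gamma$ such that the half-trees $\gamma^m\mathfrak h$ decrease to the empty set. The events $\{\emptyset\ne Y\subset\gamma^m\mathfrak h\}$ then decrease to the empty event while having the same positive probability. This is absurd.

Therefore $Y=E$ with positive probability. Choose a finite set $F\subset E$ with $\bigcap_{e\in F}\Sigma_e$ trivial. By Lemma \ref{commute}, $R(\Delta(C),N)=\prod_{e\in F}R_e\neq0$. \hfill$\blacksquare$

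\section{From the comultiplication to subgroups}

In this section $M=L(\Lambda)=P\ovt Q$, where $P$ and $Q$ are II$_1$ factors. Nothing else is assumed about $Q$.

\subsection{A symmetry of the comultiplication}

\begin{lemma}\label{symm}
If $\Delta(P)$ and $\Delta(Q)$ are both amenable relative to $M\ovt Q$, then $P$ is amenable.
\end{lemma}

{\it Proof.} Put $\cM=M\ovt M$, $N=M\ovt Q$ and $\mathcal H=L^2(\cM)=\ell^2(\Lambda\times\Lambda)$. Define an antiunitary involution $U$ of $\mathcal H$ by
\[
U\delta_{(a,b)}=\delta_{(ab^{-1},\,b^{-1})}.
\]
A direct computation gives $U(u_g\otimes1)U=u_g\otimes1$ and $U(1\otimes u_g)U=J\Delta(u_g)J$. By conjugate linearity and normality,
\[
U(M\otimes1)U=M\otimes1\qquad\text{and}\qquad U(1\otimes x)U=J\Delta(x)J\quad\text{for all }x\in M.
\]
In particular, the C$^*$-algebra $\mathcal D=C^*(M\otimes1,\,1\otimes Q,\,J\Delta(Q)J)$ satisfies $U\mathcal DU=\mathcal D$.

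Since $\Delta(Q)$ is amenable relative to $N$, the $\cM$-$\Delta(Q)$-bimodule $\mathcal H$ is weakly contained in $L^2(\cM)\otimes_NL^2(\cM)=L^2(P)\otimes\mathcal H$. On the latter space, $1\otimes P$ acts on the first leg, while the generators of $\mathcal D$ act on the second leg as they do on $\mathcal H$. Hence the product map $(1\otimes P)\odot\mathcal D\to\mathbb B(\mathcal H)$ is continuous for the minimal norm. Conjugating by $U$, so is the product map $C\odot\mathcal D\to\mathbb B(\mathcal H)$, where $C=J\Delta(P)J$.

Extend this map to $\mathbb B(\mathcal H)\otimes_{\min}\mathcal D$ by Arveson's theorem and restrict to the first leg. We obtain a u.c.p.\ map $\Psi:\mathbb B(\mathcal H)\to\mathcal D'\subset N'$ that is the identity on $C$. Since $\Delta(P)$ is amenable relative to $N$, the algebra $N'=J\langle\cM,e_N\rangle J$ carries a $C$-central state $\varphi$ that extends the trace of $C$. Then $\varphi\circ\Psi$ is a hypertrace for $C\cong P^{\mathrm{op}}$. \hfill$\blacksquare$

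\subsection{The amenable radical}

\begin{proposition}\label{radical}
If $P$ is full and $\Lambda$ has trivial amenable radical, then $\Delta(P)\nprec M\ovt Q$.
\end{proposition}

{\it Proof.} Otherwise Theorem \ref{ultra} gives $\Sigma<\Lambda$ with $P\prec L(\Sigma)$ and $L(\Sigma)\prec Q$. Put $z=z(P,\Sigma)\ne0$. By Lemma \ref{commute}, the projections $u_gzu_g^*=z(P,g\Sigma g^{-1})$ commute with each other. They generate an abelian subalgebra of $M$ normalized by $\Lambda$. By \cite[Theorem A]{AHO23}, every amenable subalgebra normalized by $\Lambda$ lies in the von Neumann algebra of the amenable radical. Hence $z=1$.

Consequently $P\prec L(\Sigma)r$ for every non-zero projection $r\in L(\Sigma)'\cap M$. Choosing $r$ with $L(\Sigma)r\prec^sQ$, we get $P\prec Q$. This is impossible because $P$ is diffuse. \hfill$\blacksquare$

\subsection{A commensurated subgroup}
Call $T\subset\Lambda$ $Q$-tight if $\{u_g\mid g\in T\}$ is $Q$-tight. Then $FTF$ is $Q$-tight for every finite $F\subset\Lambda$. The next lemma plays the role of the augmentation technique of \cite{CD-AD20}; compare \cite[Lemma 2.2]{CD26}.

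\begin{lemma}\label{trans}
Let $B\subset M$ be a tensor factor with $\Delta(B)\prec M\ovt Q$, and let $\Sigma<\Lambda$ satisfy $L(\Sigma)\prec B$. Then $\Sigma$ is $Q$-tight. Moreover, $L(\Sigma)\prec^sQ$, and $\Delta(A)\prec M\ovt Q$ whenever $A\prec L(\Sigma)$.
\end{lemma}

{\it Proof.} Since $L(\Sigma)\prec B$, there are a finite set $F$ and $\delta>0$ with $\Sigma\subset FTF$, where $T=\{g\in\Lambda\mid\|E_B(u_g)\|_2\ge\delta\}$. For $g\in T$, the element $b=E_B(u_g)\in(B)_1$ has $b(g)=\|b\|_2^2\ge\delta^2$. By \eqref{tight}, the set $T$ is $Q$-tight, and hence so is $\Sigma$.

If $r\in L(\Sigma)'\cap M$ is a non-zero projection, then $\{u_sr\mid s\in\Sigma\}$ is $Q$-tight, so $L(\Sigma)r\prec Q$. If $A\prec L(\Sigma)$, there are a finite set $F'$ and $\varepsilon>0$ with $\|\Pi_{F'\Sigma F'}(a)\|_2\ge\varepsilon$ for all $a\in\cU(A)$. As $F'\Sigma F'$ is $Q$-tight, for large $k$ we have $\|(1\otimes p_k)\Delta(a)\|_2\ge\varepsilon/2$ for all $a\in\cU(A)$. Thus $\Delta(A)\prec M\ovt Q$. \hfill$\blacksquare$

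The virtual centralizer $\Omega$ in the next proof goes back to \cite{CdSS15}. The FC-center also plays a role in \cite[Section 5.1]{AMCFQ26}.

\begin{theorem}\label{structure}
Assume that $P$ is full and $\Delta(Q)\prec M\ovt Q$. Then there is a commensurated subgroup $\Sigma<\Lambda$ with $L(\Sigma)\prec^sQ$ and $Q\prec L(\Sigma)$. Its FC-center $V$ is an amenable commensurated subgroup of $\Lambda$, and:
\begin{enumerate}
\item If $V$ is finite, then $\Lambda$ splits along $P\ovt Q$.
\item If $P$ has property (T), then $\Lambda$ splits along $P\ovt Q$.
\item If $V$ is infinite, then $\Lambda$ is inner amenable.
\end{enumerate}
\end{theorem}

{\it Proof.} Theorem \ref{ultra} gives $\Sigma$ with $Q\prec L(\Sigma)$ and $L(\Sigma)\prec Q$. By Lemma \ref{trans}, $\Sigma$ is $Q$-tight and $L(\Sigma)\prec^sQ$.

{\bf Claim 1.} $\Sigma$ is commensurated, and $x(Q)_1y$ is concentrated on left cosets of $\Sigma$ for all $x,y\in M$.

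Put $z=z(Q,\Sigma)\neq0$, and let $T\subset\Lambda$ be $Q$-tight. By \eqref{pk}, as $k\to\infty$ the vector $u_gz$ is approximated, uniformly in $g\in T$, by
\[
\sum_{i\le k}E_Q(x_i^*u_g)\,x_iz .
\]
Here $x_iz\in\cF(Q,L(\Sigma))$ and $\|E_Q(x_i^*u_g)\|\le\|x_i\|$. By Lemma \ref{conc}, the set $\{u_gz\mid g\in T\}$ is concentrated on left cosets of $\Sigma$. But the Fourier coefficient of $u_gz$ at $g$ is $\tau(z)>0$. So $T\subset F\Sigma$ for some finite $F$. Taking $T=\Sigma g$ gives $[\Sigma:\Sigma\cap g\Sigma g^{-1}]<\infty$ for every $g\in\Lambda$. Thus $\Sigma$ is commensurated.

Lemma \ref{conc}(1) now shows that $\cF(Q,L(\Sigma))$ is invariant under right multiplication by $\Lambda$. Hence $z=1$, and $(Q)_1y$ is concentrated on left cosets of $\Sigma$ for every $y\in M$. Approximating $x$ in $\|\cdot\|_2$ by elements of $\mathbb C[\Lambda]$ proves the claim.

Let $\Omega<\Lambda$ consist of the elements with finite orbit under conjugation by $\Sigma$. Then $L(\Sigma)'\cap M\subset L(\Omega)$. Since $\Sigma$ is commensurated, $\Omega$ is normal, and so $V=\Sigma\cap\Omega$ is commensurated.

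{\bf Claim 2.} There are a non-zero projection $r\in L(\Omega)$ and a decomposition $rMr=P_1\ovt Q_1$ such that $P_1\subset rL(\Omega)r$, the factor $P_1$ is conjugate to a corner of $P$, and $(Q_1)_1$ is concentrated on left cosets of $\Sigma$.

Since $L(\Sigma)\prec Q$, there are a corner $\tilde Q=q\mathbb M_m(Q)q$, a unital normal $*$-homomorphism $\theta:L(\Sigma)\to\tilde Q$ and a non-zero partial isometry $w\in\mathbb M_{1,m}(M)q$ with $xw=w\theta(x)$ for all $x\in L(\Sigma)$. Then $w^*w\in D\ovt P$, where $D=\theta(L(\Sigma))'\cap\tilde Q$. Comparing center valued traces, we find non-zero projections $d\in D$ and $e\in P$ such that $d\otimes e$ is subequivalent to $w^*w$ in $D\ovt P$. Multiplying $w$ on the right by a partial isometry of $D\ovt P$, we may assume that $w^*w=d\otimes e$. Put
\[
r=ww^*,\qquad P_1=w(d\otimes ePe)w^*,\qquad Q_1=w(d\tilde Qd\otimes e)w^* .
\]
Both $r$ and $P_1$ commute with $L(\Sigma)$, so they lie in $L(\Omega)$. Each element of $(Q_1)_1$ has the form $\sum_{i,j}w_iy_{ij}ew_j^*$ with $y_{ij}\in(Q)_1$, where the $w_i$ are the entries of $w$. So Claim 1 gives the last assertion of Claim 2.

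(1) By the splitting theorem of Ge and Kadison \cite{GK96}, $rL(\Omega)r=P_1\ovt D_1$ for a subalgebra $D_1\subset Q_1$. If $V$ is finite, then $F\Sigma\cap\Omega$ is finite for every finite $F$. By Claim 2, $(D_1)_1$ is then $\|\cdot\|_2$-precompact, so $D_1$ has a minimal projection. Hence $L(\Omega)\prec P$. Also $P\prec L(\Omega)$, and Theorem \ref{split} applies with $\Theta=\Omega$.

(2) Enumerate $\Omega$, let $\Sigma_j$ be the centralizer in $\Sigma$ of its first $j$ elements, and put $\Omega_j=C_\Lambda(\Sigma_j)$. Then $[\Sigma:\Sigma_j]<\infty$, and the groups $\Omega_j$ increase to $\Omega$. Since $P_1\subset rL(\Omega)r$ has property (T), we get $P_1\prec L(\Omega_j)$, and hence $P\prec L(\Omega_j)$, for some $j$. On the other hand $Q\prec L(\Sigma_j)$, so $L(\Omega_j)\subset L(\Sigma_j)'\cap M\prec P$. Theorem \ref{split} applies with $\Theta=\Omega_j$.

(3) Let $O_j$ be finite sets, invariant under conjugation by $\Sigma$, that increase to $\Omega$. The centralizer of $O_j$ in $V$ has finite index in $V$, so it is an infinite union of finite conjugacy classes of $\Sigma$. Choose such a class $X_j$ for each $j$, so that the $X_j$ leave every finite set. Any weak$^*$ limit point of the uniform measures on the $X_j$ is an atomless mean that is invariant under conjugation by $\Sigma\Omega$.

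By Claim 2, the group $\cU(Q_1)\cU(P_1)$, which generates $rMr$, is concentrated on left cosets of $\Sigma\Omega$. Thus $M\prec L(\Sigma\Omega)$, and so $[\Lambda:\Sigma\Omega]<\infty$. Averaging over the cosets gives a conjugation invariant atomless mean on $\Lambda$. \hfill$\blacksquare$

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{A}}
The class $\mathscr C$ and the hypotheses on the $M_i$ are invariant under amplification, so we may assume that $t=1$. Put $M=L(\Lambda)$ and $M_{\widehat j}=\bar\otimes_{i\neq j}M_i$. If $M_0=\mathbb C$ and $n=1$, there is nothing to prove. Otherwise $P=M_n$ and $Q=M_{\widehat n}$ are II$_1$ factors. Conditions (c) and (d) pass to direct factors of $\Lambda$. By induction on $n$, it therefore suffices to show that $\Lambda$ splits along $P\ovt Q$.

{\bf Cases (c) and (d).} In both cases $\Lambda$ has trivial amenable radical, since a non-trivial normal subgroup of an icc group is infinite. So $\Delta(P)\nprec M\ovt Q$ by Proposition \ref{radical}. By Theorem \ref{dich}, $\Delta(Q)$ is amenable relative to $M\ovt Q$. By Lemma \ref{symm}, $\Delta(P)$ is not. A second application of Theorem \ref{dich} gives $\Delta(Q)\prec M\ovt Q$.

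Now apply Theorem \ref{structure}. In case (c), the group $V$ is finite. In case (d), either $P$ has property (T) or $V$ is finite by part (3) of that theorem. Hence $\Lambda$ splits.

{\bf Cases (a) and (b).} Fix $j\ge1$, and suppose that $\Delta(M_j)$ is amenable relative to $M\ovt M_{\widehat k}$ for every $k\geq1$. Then it is amenable relative to $M\ovt M_0$. In case (a), this contradicts Lemma \ref{comult}(2). In case (b), the flip of $M\ovt M$ fixes $\Delta(M_j)$, so $\Delta(M_j)$ is also amenable relative to $M_0\ovt M$, and hence relative to $M_0\ovt M_0$. Property (T) then gives $\Delta(M_j)\prec M_0\ovt M_0$, which (b) excludes.

By Theorem \ref{dich}, there is therefore a map $f$ from $\{1,\dots,n\}$ to itself with
\[
\Delta(M_{\widehat j})\prec M\ovt M_{\widehat{f(j)}}\qquad\text{for all }j\geq1.
\]
We show that $f$ is the identity, following the scheme of \cite[Theorem 4.3]{Dr20}. Suppose that $k=f(i)\neq i$, and put $l=f(k)$. Theorem \ref{ultra} gives $\Sigma$ with $M_{\widehat i}\prec L(\Sigma)$ and $L(\Sigma)\prec M_{\widehat k}$. By Lemma \ref{trans}, $\Delta(M_{\widehat i})\prec M\ovt M_{\widehat l}$. Since $M_i\subset M_{\widehat k}$, Lemma \ref{comult}(3) shows that the unit balls of both $\Delta(M_{\widehat i})$ and $\Delta(M_i)$ are $(M\ovt M_{\widehat l})$-tight. So is their product. Hence $\Delta(M)\prec M\ovt M_{\widehat l}$, contrary to Lemma \ref{comult}(1).

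In particular $\Delta(Q)\prec M\ovt Q$. In case (b), Theorem \ref{structure}(2) finishes the proof. In case (a), we have $\Delta(P)\prec^sM\ovt M_{\widehat j}$ for $1\le j<n$, and hence $\Delta(P)\prec M\ovt P$ by \cite[Lemma 2.8]{DHI16}. Here $Q$ is full, being a finite tensor product of full factors. So Theorem \ref{ultra} gives $\Theta<\Lambda$ with $P\prec L(\Theta)$ and $L(\Theta)\prec P$. Together with the subgroup $\Sigma$ from Theorem \ref{structure}, this verifies the hypotheses of Theorem \ref{split}. \hfill$\blacksquare$

\subsection{Proof of Corollary \ref{B}}
By \cite{BKKO14}, a reduced group C$^*$-algebra has a unique trace if and only if the group has trivial amenable radical. So $\Lambda$ has trivial amenable radical, and the isomorphism extends to an isomorphism $L(\Lambda)\cong L(\Gamma)$. If $\Gamma$ is properly proximal, then so is $\Lambda$ \cite{IPR19}, and $\Lambda$ is not inner amenable \cite{BIP18}. Thus Theorem \ref{A}(d) applies with $M_0=L(\Gamma_0)$. \hfill$\blacksquare$

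\subsection{Proof of Theorem \ref{C}}
For $n\geq1$, put $q_n=2^{n+1}$ and $k_n=q_n-1$. Let $V_n$ be the group of invertible affine transformations of the field with $q_n$ elements. Then
\[
L(V_n)=\mathbb M_{k_n}\oplus\mathbb C^{k_n}.
\]
The unit $z_n$ of the matrix summand has trace $1-1/q_n$, and a minimal projection $f_n\le z_n$ has trace $1/q_n$. Define
\[
\Lambda_0=\mathbb F_\infty,\qquad\Lambda_n=(\Lambda_{n-1}\times V_n)*\mathbb F_\infty,\qquad\Lambda=\bigcup_n\Lambda_n .
\]
Note that $\Lambda$ contains $\Lambda_n\times\bigoplus_{m>n}V_m$ for every $n$.

Let $g,h\in\Lambda_n$ be non-trivial, and let $s$ be a generator of the free group added at stage $n+1$. Then $g$ does not commute with $shs^{-1}$, and the subgroups $s^j\langle g\rangle s^{-j}$, $j\in\mathbb Z$, generate their free product. So $\Lambda$ is icc, its amenable radical is trivial, and no two non-trivial normal subgroups commute.

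We use two results of Dykema \cite{Dy93}. First, the free product of $L(\mathbb F_\infty)$ with a finite direct sum of matrix algebras and copies of $L(\mathbb F_\infty)$ is isomorphic to $L(\mathbb F_\infty)$. Second \cite[Theorem 1.2]{Dy93}, if $e$ is a minimal projection of $\mathbb M_d$, then
\begin{equation}\label{dyk}
e\big[((\mathbb M_d\otimes A)\oplus B)*C\big]e=(e\otimes A)*e\big[(\mathbb M_d\oplus B)*C\big]e .
\end{equation}
By the first result, $L(\Lambda_n)\cong L(\mathbb F_\infty)$ for all $n$. Recall also that all corners of $L(\mathbb F_\infty)$ are isomorphic to it.

Put $e_0=1$, $e_n=f_1\cdots f_n$ and $P_n=e_nL(\Lambda_n)e_n$. We have $\tau(e_{n-1})=1/m$ for the integer $m=q_1\cdots q_{n-1}$, so $L(\Lambda_{n-1})=\mathbb M_m\otimes P_{n-1}$ with $e_{n-1}$ minimal in $\mathbb M_m$. Hence
\[
L(\Lambda_{n-1}\times V_n)=(\mathbb M_{mk_n}\otimes P_{n-1})\oplus L(\mathbb F_\infty)^{\oplus k_n},
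\]
and $e_n$ is a minimal projection of $\mathbb M_{mk_n}$. By \eqref{dyk}, $P_n=P_{n-1}f_n*L(\mathbb F_\infty)$. The tracial inductive limit of the $P_n$ along the maps $x\mapsto xf_n$ is therefore an infinite free product of copies of $L(\mathbb F_\infty)$. So it is isomorphic to $L(\mathbb F_\infty)$.

Now put $M=L(\Lambda)$ and $z=\bigwedge_nz_n$. Then $\tau(z)=\prod_n(1-1/q_n)>0$. The algebras
\[
A_n=L(V_1\times\dots\times V_n)z\cong\mathbb M_{k_1\cdots k_n}
\]
increase and generate a copy of $R$ with unit $z$. Since $\bigwedge_{m>n}z_m$ commutes with $L(\Lambda_n)$, the sets $C_n=zL(\Lambda_n)z$ are von Neumann algebras. They increase and generate $zMz$.

Write $C_n=A_n\otimes\tilde P_n$, where $\tilde P_n=A_n'\cap C_n$. The algebra $C_n$ commutes with $V_m$ for all $m>n$. So $\tilde P_n$ commutes with $R$, and $\tilde P_n\subset\tilde P_{n+1}$. Cutting by the minimal projection $e_nz$ of $A_n$ identifies $\tilde P_n$ with $P_n$, and identifies the inclusion $\tilde P_{n-1}\subset\tilde P_n$ with $x\mapsto xf_n$. Hence $\bigvee_n\tilde P_n\cong L(\mathbb F_\infty)$, and
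\[
zMz=R\ovt\bigvee_n\tilde P_n\cong R\ovt L(\mathbb F_\infty).
\]
Since $M$ is a factor and every amplification of $R$ is isomorphic to $R$, we conclude that $M\cong R\ovt L(\mathbb F_\infty)$. \hfill$\blacksquare$

In this example, $\bigoplus_nV_n$ is an infinite amenable commensurated subgroup of $\Lambda$, as Theorem \ref{A}(c) requires.

\end{document}
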